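\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{tightthm}{Tightness theorem}
\newtheorem*{limitthm}{Limit theorem}
\newtheorem*{delaythm}{Delay theorem}
\newtheorem*{ratiothm}{Ratio theorem}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title{On tightness and limit laws in heavy-tailed\\ branching random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
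Let $M_n$ be the position of the leftmost particle in generation $n$ of a
supercritical branching random walk on $\R$ with finite families. We
characterize the walks for which $M_n$ can be centered so as to be tight: this
is possible if and only if $M_n/n$ does not tend to $-\infty$. If the speed is
finite and the mean number of children is finite, we show that the centered
minimum converges in law to a randomly shifted Gumbel distribution, unless the
walk is lattice or a particle has on average at least one child at the leftmost
possible displacement. No further moment condition is needed, and the walk need
not be in the boundary case. Both results follow from a ratio limit theorem for
the distribution function of $M_n$.

For independent displacements we also find the order of the correction to
linear motion, for every offspring distribution of finite mean. Heavy tails make
the familiar logarithmic correction polynomial, or even almost linear.
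\end{abstract}

\section{Introduction}

This paper determines the branching random walks on $\R$ whose leftmost particle
has bounded fluctuations, and proves a limit law for that particle without the
usual moment conditions. The walk starts from one particle at the origin. A
particle at $x$ is replaced in the next generation by particles at
$x+V_1,\dots,x+V_N$, with an independent copy of the random vector
$(V_1,\dots,V_N)$ used for each particle. The displacements $V_i$ may depend on
each other and on $N$ in any way. The only standing assumptions are
\[
N<\infty\ \text{ almost surely},\qquad 1<\E\{N\}\le\infty .
\]
Write $X(v)$ for the position of a particle $v$ and $|v|$ for its generation.
Let $Z_n$ be the size of generation $n$, and let $M_n=\min_{|v|=n}X(v)$, with
$\min\emptyset=\infty$. The process survives with some probability $s>0$, and
$\Pr^*$ denotes the law conditioned on survival. The intensity of the
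displacements and its Laplace transform are
\[
\mu(B)=\E\sum_{i\le N}\one\{V_i\in B\},\qquad
\phi(\theta)=\int e^{-\theta y}\,\mu(dy)\in(0,\infty].
\]

The main example is the \emph{i.i.d.\ model}. Here $N$ has an offspring
distribution $Z$, and the $V_i$ are independent copies of a displacement $W$,
independent of $N$. Amini, Devroye, Griffiths and Olver \cite{ADGO} studied it
for $W\ge0$ and for $Z$ so heavy-tailed that its mean is infinite. In that range
$M_n$ may even stay bounded, which is called explosion. At the other end,
A\"id\'ekon \cite{Ai} proved that $M_n$ has a limit law after centering when
$\E\{Z\log^2Z\}<\infty$ and $W$ satisfies suitable conditions. The question of
what is really needed for tightness, and for a limit law, goes back to
Hammersley \cite{Ham} and was raised again by Aldous and Bandyopadhyay
\cite{AB}.

\subsection*{Reduction to the regular case}

If $\phi(\theta)<\infty$ for some $\theta>0$, the theorem of Hammersley
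\cite{Ham}, Kingman \cite{Kin} and Biggins \cite{Big} (see \cite[Chapter 1]{Shi})
states that
\begin{equation}\label{eq:speed}
\frac{M_n}{n}\longrightarrow\gamma:=-\inf_{\theta>0}\frac{\log\phi(\theta)}{\theta}
\qquad\Pr^*\text{-almost surely}.
\end{equation}
Let $b=\inf\supp\mu$ and $H=\mu(\{b\})$, with $H=0$ when $b=-\infty$. Every walk
belongs to exactly one of three cases.

\medskip
$\bullet$ \textsc{Case I}: $\phi(\theta)<\infty$ for some $\theta>0$, and $H<1$.
We call such a walk \emph{regular}. The function $\log\phi(\theta)/\theta$ is
lower semicontinuous and tends to $\infty$ as $\theta\downarrow0$. As
$\theta\to\infty$, it tends to $\infty$ if $b=-\infty$. Otherwise it tends to
$-b$ from below, because $e^{\theta b}\phi(\theta)\to H$. So the infimum in
\eqref{eq:speed} is attained at some $\theta_*\in(0,\infty)$. Replacing each
$V_i$ by $\theta_*(V_i-\gamma)$ gives a \emph{normalized} walk, for which
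\begin{equation}\label{eq:norm}
\phi(1)=1\qquad\text{and}\qquad\gamma=0 .
\end{equation}
The support of $\mu$ has at least two points, since $H<1<\E\{N\}$. For a
normalized walk $\phi\ge1$, so strict convexity gives $\phi(\theta)>1$ for all
$\theta\ge0$ other than $1$. Note that $\phi$ may be infinite on either side of
$1$. In particular, we do not assume the \emph{boundary case}
$\int ye^{-y}\mu(dy)=0$.

\medskip
$\bullet$ \textsc{Case II}: $b>-\infty$, and either $H\ge1$ or
$\phi\equiv\infty$ on $(0,\infty)$. Here $M_n-bn$ is nondecreasing, and whether
it is bounded is the explosion problem of \cite{Bra78,ADGO}. Tightness follows
from an argument of Dekking and Host \cite{DH}.

\medskip
$\bullet$ \textsc{Case III}: $b=-\infty$ and $\phi\equiv\infty$ on $(0,\infty)$.
Here $M_n/n\to-\infty$ on survival (Lemma \ref{lem:super}).

\medskip
Almost all of our work concerns regular walks.

\subsection*{A simple necessary condition for tightness}

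Suppose that $(M_n-a_n)$ is tight under $\Pr^*$. Choose $L$ so that, with
probability at least $1-s/8$, we have $N\le L$ and $V_i\ge-L$ for all $i$. There
is a constant $C$ such that, for large $n$,
\[
\Pr\{M_n\le a_n-C\}\le \frac{s}{8L}\qquad\text{and}\qquad
\Pr\{M_n\le a_n+C\}\ge\frac s2 .
\]
A union bound over the first generation gives
$\Pr\{M_{n+1}\le a_n-C-L\}\le s/4$. Hence $a_{n+1}\ge a_n-2C-L$ for large $n$. So
$a_n/n$ is bounded below, and tightness fails in Case III.

\subsection*{Main results}

One might expect other obstructions. If the tails of the family size or of the
displacements are irregular, then a very rare kind of family could first appear
around some generation and throw the minimum a long way to the left. Our first
result is that a superlinear speed is the only obstruction.

\begin{tightthm}
There is a deterministic sequence $(a_n)$ such that $(M_n-a_n)$ is tight under
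$\Pr^*$ if and only if the displacements are bounded below or
$\phi(\theta)<\infty$ for some $\theta>0$.
\end{tightthm}

In the i.i.d.\ model the condition says that either $W$ is bounded below, or
$\E\{Z\}<\infty$ and $\E\{e^{-\theta W}\}<\infty$ for some $\theta>0$.

A regular walk is \emph{lattice} if $\supp\mu\subseteq b_0+h\Z$ for some
$b_0\in\supp\mu$ and $h>0$. We then take $h$ maximal and put $\Lat_n=nb_0+h\Z$
for $n\in\Z$. For a nonlattice walk we put $\Lat_n=\R$. In both cases
$M_n\in\Lat_n\cup\{\infty\}$.

\begin{limitthm}
Let the walk be regular. Suppose that $\E\{N\}<\infty$ or, more generally, that
$\phi(\theta)<\infty$ for some $\theta\in[0,\theta_*)$. Then there are a random
variable $Y\ge0$ with $\Pr\{Y>0\}=s$, and a sequence $(a_n)$ with
$a_{n+1}-a_n\to\gamma$, such that
\begin{equation}\label{eq:limit}
\sup_{x\in\Lat_n}\Bigl|\Pr\{M_n>x\}-\E\bigl\{\exp\bigl(-Ye^{\theta_*(x-a_n)}\bigr)\bigr\}\Bigr|
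\longrightarrow0 .
\end{equation}
\end{limitthm}

In the nonlattice case, then, $\theta_*(M_n-a_n)$ converges in law under $\Pr^*$
to $\log(E/Y^*)$. Here $E$ is standard exponential, and $Y^*$ is independent of
$E$ and distributed as $Y$ conditioned to be positive. The two theorems lead to a
second characterization.

\begin{corollary}\label{cor:iff}
Suppose that $\E\{N\}<\infty$ and $H<1$. Then $M_n$ can be centered so as to
converge in law under $\Pr^*$ if and only if $\phi(\theta)<\infty$ for some
$\theta>0$ and the walk is nonlattice.
\end{corollary}

The shape of the limit is universal, but the centering is not. Under the
conditions of \cite{Ai}, the \emph{delay} $a_n-\gamma n$ is
$\frac{3}{2\theta_*}\log n+O(1)$. For the i.i.d.\ model we can find its order for
every offspring distribution of finite mean. Put
\[
q(y)=\E\bigl\{Z\,\one\{Z>e^y\}\bigr\},\qquad
\Psi(n)=\inf_{y\ge0}\Bigl\{\int_0^y\sqrt{q(z)}\,dz+n\,q(y)\Bigr\}.
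\]

\begin{delaythm}
Consider a regular i.i.d.\ model with $\E\{e^{-\theta W}\}<\infty$ for some
$\theta>\theta_*$. This covers every model with $W\ge0$, $\E\{Z\}<\infty$ and
$H<1$. Then there are constants $c,C>0$ such that, for large $n$,
\[
c\bigl(\log n+\Psi(n)\bigr)\le a_n-\gamma n\le C\bigl(\log n+\Psi(n)\bigr).
\]
\end{delaythm}

For example, if $\Pr\{Z>k\}$ is of order $k^{-1}(\log k)^{-1-\alpha}$ with
$0<\alpha<2$, then the delay is of order $n^{(2-\alpha)/(2+\alpha)}$.

Earlier proofs of a limit law for general displacements first locate the minimum
to within $O(1)$. We avoid this step, and compare the distribution function
\[
u_n(x)=\Pr\{M_n\le x\}
\]
directly with its own translates in time and space.

\begin{ratiothm}
Let the walk be regular and normalized. For all $j\in\Z$, $a\in\Lat_j$ and
$\eps>0$, there are constants $c,C>0$ such that
\[
u_n(x)\le e^{\eps}\max\{1,e^{-a}\}\,u_{n+j}(x+a+\eps)+Ce^{x-cn}
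\qquad\text{for all }n\ge|j|,\ x\in\R .
\]
\end{ratiothm}

The error term is negligible when $x=o(n)$. So the law of large numbers
\eqref{eq:speed} is the only information on the location of $M_n$ that we need.

\subsection*{Further related work}

Dekking and Host \cite{DH} proved tightness for displacements bounded on one
side. Bramson and Zeitouni \cite{BZ} allowed unbounded displacements, under a
uniform decay condition on their tails and a moment of order $1+\eps$ for $N$.
Bachmann \cite{Bac} obtained convergence around a quantile for independent
displacements with a log-concave density. The logarithmic delay was studied by
McDiarmid \cite{McD}, and identified by Addario-Berry and Reed \cite{ABR} and by
Hu and Shi \cite{HS}.

A\"id\'ekon's theorem \cite{Ai} concerns the boundary case, with a second moment
condition on the displacements and conditions of $L\log^2L$ type on the family;
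see also Bramson, Ding and Zeitouni \cite{BDZ}. Chen \cite{Chen} showed that the
latter conditions are necessary for the derivative martingale, on which these
proofs rest, to have a nonzero limit. Outside the boundary case, Barral, Hu and
Madaule \cite{BHM} obtained a limit law under a regular variation hypothesis. For
$\E\{N\}<\infty$, the Limit theorem contains the convergence statements of these
papers. It does not replace them: they identify the centering exactly, and
\cite{Ai} allows infinite families and does not need $\phi$ to be finite to the
left of $\theta_*$. We know of no earlier tightness theorem or limit law that
holds for all regular walks with $\E\{N\}<\infty$.

For branching Brownian motion, convergence around the median follows from the
work of Kolmogorov, Petrovsky and Piskunov and of McKean; see \cite{Bra83}. It
relies on counting sign changes, a tool which is not available for general
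displacements. Bouin and Henderson \cite{BH} found the exponent
$(2-\alpha)/(2+\alpha)$ for the Fisher--KPP equation with a logarithmically
singular nonlinearity. The Delay theorem is a counterpart of their result, and
its proof uses a Feynman--Kac formula in the manner of Bramson \cite{Bra83}.

The Ratio theorem is modeled on the ratio limit theorems for random walks
\cite{KO}. Its proof borrows an idea from the theory of random walks of zero
entropy \cite{KV}: a subexponential total cost forces a function to be nearly
constant along typical steps. To identify the limit we use the description of
traveling waves by Alsmeyer, Biggins and Meiners \cite{ABM}.

\subsection*{Organization of the paper}

Section \ref{sec:prel} collects the standard facts that we use. The Ratio theorem
and the Tightness theorem are proved in Section \ref{sec:tight}. Section
\ref{sec:limit} contains the proofs of the Limit theorem and Corollary
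\ref{cor:iff}, and an application to partition functions. The Delay theorem is
proved in Section \ref{sec:delay}, which ends with examples.

\section{Preliminaries}\label{sec:prel}

The letters $c$ and $C$ denote positive constants which do not depend on $n$ or
$x$, and which may change from line to line.

\subsection*{The recursion}

For measurable $f:\R\to[0,1]$, put
\[
Tf(x)=1-\E\prod_{i\le N}\bigl(1-f(x-V_i)\bigr),\qquad\text{so that}\qquad
T^tf(x)=1-\E\prod_{|v|=t}\bigl(1-f(x-X(v))\bigr).
\]
The operator $T$ is monotone and commutes with translations. By the branching
property, $u_n=T^nu_0$ with $u_0=\one_{[0,\infty)}$. Since $Z_t\to\infty$ on
survival,
\begin{equation}\label{eq:surv}
1-\E\{(1-p)^{Z_t}\}\longrightarrow s\qquad\text{as }t\to\infty,\text{ for every }p\in(0,1].
\end{equation}
In particular $\Pr\{Z_n>0\}\to s$, and so $u_n(x)-s\,\Pr^*\{M_n\le x\}\to0$
uniformly in $x$. We use the quantile
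\[
m_n=\min\{x:u_n(x)\ge s/2\}.
\]
For a regular walk, $m_n\in\Lat_n$.

For a normalized walk, $\nu(dy)=e^{-y}\mu(dy)$ is a nondegenerate probability
measure. Let $(S_n)$ be a random walk with steps of law $\nu$, and let $\nu_t$ be
the law of $S_t$. The positions in generation $t$ have intensity
$e^y\nu_t(dy)$. By the Kolmogorov--Rogozin inequality \cite{Pet}, $\nu_n$ gives
mass at most $Cn^{-1/2}$ to any interval of length one. Therefore
\begin{equation}\label{eq:first}
u_n(x)\le\E\bigl\{e^{S_n}\one\{S_n\le x\}\bigr\}\le e^x\min\{1,Cn^{-1/2}\},
\qquad\text{and so}\qquad m_n\ge\tfrac12\log n-C.
\end{equation}

\subsection*{Superlinear speed}

\begin{lemma}\label{lem:super}
In Case III, $M_n/n\to-\infty$ almost surely on survival.
\end{lemma}

\begin{proof}
Fix $A>0$. Keep only the children $i\le L$ with $|V_i|\le L$, and let $\phi_L$ be
the resulting Laplace transform. It is continuous, and it increases to $\phi$ as
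$L\to\infty$. Since $b=-\infty$, there are $L_0$ and $\theta_1$ with
$\phi_{L_0}(\theta)>e^{A\theta}$ for all $\theta\ge\theta_1$. The open sets
$\{\theta:\phi_L(\theta)>e^{A\theta}\}$ increase with $L$ and cover
$[0,\theta_1]$. By compactness, there is an $L$ with
$\phi_L(\theta)>e^{A\theta}$ for all $\theta\ge0$.

This truncated walk is supercritical, and by \eqref{eq:speed} its speed is at
most $-A$. So the event $\{\limsup M_n/n\le-A\}$ has probability $p>0$. The event
occurs as soon as it occurs for the descendants of one particle of generation
$t$. Hence $p\ge1-\E\{(1-p)^{Z_t}\}$ for all $t$, and $p\ge s$ by
\eqref{eq:surv}.
\end{proof}

\subsection*{A criterion for tightness}

The next lemma is a form of the argument of Dekking and Host \cite{DH}.

\begin{lemma}\label{lem:DH}
Suppose that for all $t\ge1$ and $\eps>0$ there is a constant $C$ such that
\begin{equation}\label{eq:noburst}
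u_{n+t}(x)\le u_n(x+C)+\eps\qquad\text{for all large $n$ and all }x .
\end{equation}
Then $u_n(m_n-y)\to0$ and $u_n(m_n+y)\to s$, as $n\to\infty$ and then
$y\to\infty$. That is, $(M_n-m_n)$ is tight under $\Pr^*$.
\end{lemma}

\begin{proof}
Let $\eps<s/6$. By \eqref{eq:surv}, there is a $t$ with
$1-\E\{(1-\eps)^{Z_t}\}\ge s-\eps$. Choose $L$ so that, with probability at least
$1-\eps$, all of generation $t$ lies to the left of $L$. If $u_n(x)\ge\eps$, then
\[
u_{n+t}(x+L)=T^tu_n(x+L)\ge s-2\eps .
\]
For large $n$, \eqref{eq:noburst} then gives $u_n(x+L+C)\ge s-3\eps$. Taking
$x=m_n$ shows that $u_n(m_n+L+C)\ge s-3\eps$. Since $u_n(m_n-1)<s/2<s-3\eps$, the
same implication shows that $u_n(m_n-1-L-C)<\eps$.
\end{proof}

\subsection*{Traveling waves}

Let $\mathbb H$ be the closed subgroup of $\R$ generated by $\supp\mu$. For a
regular walk it is the closure of $\bigcup_j\Lat_j$. The operator $T$ also acts
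on functions defined on $\mathbb H$.

\begin{theorem}[Alsmeyer, Biggins and Meiners {\cite[Section 2]{ABM}}]\label{thm:ABM}
Suppose that $\phi(1)=1<\phi(\theta)$ for all $\theta\in[0,1)$, and that
$\phi(\theta)<\infty$ for some $\theta\in[0,1)$. There is a random variable
$Y\ge0$ with the following property. Let $w:\mathbb H\to[0,1]$ be continuous and
nondecreasing, with $w=Tw$ and $w(-\infty)=0$, and suppose that $w$ takes some
value in $(0,1)$. Then for some $\tau\in\R$,
\[
w(x)=g(x+\tau)\quad\text{for all }x\in\mathbb H,\qquad\text{where }\ 
g(x)=1-\E\{\exp(-Ye^x)\}.
\]
\end{theorem}

This is their description of the monotone solutions of the smoothing equation
with weights $e^{-V_i}$, under their conditions (A1)--(A3) and (A4b), written in
a logarithmic variable. When $\mathbb H$ is discrete, one extends $w$ to a
left-continuous step function on $\R$. Their solutions then contain a periodic
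factor, which is constant on $\mathbb H$.

\section{Proof of the Tightness theorem}\label{sec:tight}

The main task is the Ratio theorem, and we first describe the idea. Given that
$M_n\le x$, follow the first line of descent, in lexicographic order, which ends
to the left of $x$. Its law has density at most $e^x/u_n(x)$ with respect to that
of $(S_i)$. Near the minimum this bound is $e^{o(n)}$. So most stretches of the
line look like the random walk, which forces $e^{-y}u_k(y)$ to be almost constant
around them. The inequality we want therefore holds somewhere along the line, and
the concavity of $T$ carries it back to the starting point.

\subsection*{Proof of the Ratio theorem}

Fix $j$, $a$ and $\eps$, and let $\Lambda=e^\eps\max\{1,e^{-a}\}$. For
$k\ge|j|$, define
\[
\bar u_k(x)=u_{k+j}(x+a+\eps),\qquad d_k=(u_k-\Lambda\bar u_k)^+ .
\]
Note that $\bar u_{k+1}=T\bar u_k$. Let $D_k$ be the least constant such that
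\[
d_k(x)\le D_k\sqrt{e^xu_k(x)}\qquad\text{for all }x\in\R .
\]
By \eqref{eq:first} we have $d_k(x)\le u_k(x)\le e^x$. Hence $D_k\le1$ and
$d_k(x)\le D_ke^x$. It therefore suffices to prove that $D_k$ tends to zero
exponentially fast.

Fix $n$ and $x$ with $u_n(x)>0$; if $u_n(x)=0$, then $d_n(x)=0$. For
$1\le t\le n-|j|$, order generation $t$ lexicographically and define a measure
\[
\lambda_t(B)=\E\sum_{|v|=t}\one\{X(v)\in B\}
\prod_{|v'|=t,\ v'<v}\bigl(1-u_{n-t}(x-X(v'))\bigr).
\]
The identity $1-\prod_i(1-p_i)=\sum_ip_i\prod_{i'<i}(1-p_{i'})$ shows that
\begin{equation}\label{eq:lin}
T^tf(x)\ge\int f(x-y)\,\lambda_t(dy)\qquad\text{whenever }0\le f\le u_{n-t},
\end{equation}
with equality for $f=u_{n-t}$. The measure $\lambda_t$ is at most the intensity
of generation $t$. So $\lambda_t(dy)=\kappa_t(y)e^y\nu_t(dy)$ for some function
$0\le\kappa_t\le1$. Put
\[
r_t(y)=\frac{e^y\,u_{n-t}(x-y)}{u_n(x)},\qquad B_t=\{y:d_{n-t}(x-y)>0\}.
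\]
The case of equality in \eqref{eq:lin} reads
\begin{equation}\label{eq:mass}
\int\kappa_t\,r_t\,d\nu_t=1 .
\end{equation}

\begin{claim}\label{cl:one}
We have
$\displaystyle d_n(x)\le D_{n-t}\sqrt{e^xu_n(x)}\int_{B_t}\kappa_t\sqrt{r_t}\,d\nu_t$.
\end{claim}

\begin{proof}
Let $f=(u_{n-t}-d_{n-t})/\Lambda=\min\{u_{n-t}/\Lambda,\bar u_{n-t}\}$. Then
$f\le\bar u_{n-t}$, and $f\le u_{n-t}$ because $\Lambda\ge1$. By monotonicity and
\eqref{eq:lin},
\[
\Lambda\bar u_n(x)\ge\Lambda\,T^tf(x)\ge u_n(x)-\int d_{n-t}(x-y)\,\lambda_t(dy).
\]
Hence
\[
d_n(x)\le\int_{B_t}d_{n-t}(x-y)\,\lambda_t(dy)
\le D_{n-t}\int_{B_t}\sqrt{e^{x-y}u_{n-t}(x-y)}\;\kappa_t(y)\,e^y\,\nu_t(dy).
\]
It remains to note that
$e^y\sqrt{e^{x-y}u_{n-t}(x-y)}=\sqrt{e^xu_n(x)\,r_t(y)}$.
\end{proof}

Call a point $y$ \emph{$t$-good} if $\kappa_t(y)\ge1/2$ and
$e^{-\eps/4}\le r_t(y)\le e^{\eps/4}$, and \emph{$t$-bad} otherwise. Let
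$\eta=\frac14(1-e^{-\eps/8})^2$.

\begin{claim}\label{cl:two}
We have
$\displaystyle\int\kappa_t\sqrt{r_t}\,d\nu_t\le1-\eta\,\nu_t\{y:y\text{ is $t$-bad}\}$.
\end{claim}

\begin{proof}
Expanding the square and using \eqref{eq:mass}, we find
\[
\int\kappa_t\sqrt{r_t}\,d\nu_t
=1-\frac12\int\Bigl[(1-\kappa_t)+\kappa_t\bigl(\sqrt{r_t}-1\bigr)^2\Bigr]d\nu_t .
\]
The expression in brackets is nonnegative, and it is at least $2\eta$ at every
$t$-bad point.
\end{proof}

The two claims with $t=1$ show that $D_k$ is nonincreasing. To get a strict
decrease, we compare two stretches of the random walk whose lengths differ by $j$
and whose sums differ by about $a$.

The pairs $(t-t',\sigma-\sigma')$, where $t,t'\ge1$, $\sigma\in\supp\nu_t$ and
$\sigma'\in\supp\nu_{t'}$, form a subgroup of $\Z\times\R$ which contains
$\{1\}\times\supp\mu$. The differences of points of $\supp\mu$ generate a dense
subgroup of $\Lat_0$. Since $a\in\Lat_j$, we can therefore choose
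$t,t',\sigma,\sigma'$ with
\[
t-t'=j\qquad\text{and}\qquad|\sigma-\sigma'-a|\le\eps/8 .
\]
Let $I$ and $I'$ be the open intervals of radius $\eps/8$ around $\sigma$ and
$\sigma'$. Put $p=\min\{\nu_t(I),\nu_{t'}(I')\}>0$ and $\ell=\max\{t,t'\}$. None
of these choices depends on $n$ or $x$. We show that, for $n\ge|j|+\ell$,
\begin{equation}\label{eq:contract}
d_n(x)\le(1-c)\,D_{n-\ell}\sqrt{e^xu_n(x)},\qquad\text{where }
c=\min\Bigl\{\frac{\eta p}2,\ \frac{pe^{-\eps/8}}4\Bigr\}.
\end{equation}

Suppose first that the $t$-bad points have $\nu_t$-measure at least $p/2$, or
that the $t'$-bad points have $\nu_{t'}$-measure at least $p/2$. Then
\eqref{eq:contract} follows from the two claims, applied with $t$ or with $t'$,
and from the monotonicity of $D_k$.

Otherwise $I'$ contains a $t'$-good point $y'$, and the set $J$ of $t$-good
points of $I$ has $\nu_t(J)\ge p/2$. Let $y\in J$. Then $|y-y'-a|\le3\eps/8$.
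Using the bounds on $r_t(y)$ and $r_{t'}(y')$, and then the monotonicity of
$u_{n-t'}=u_{n-t+j}$, we get
\begin{align*}
u_{n-t}(x-y)=e^{-y}r_t(y)\,u_n(x)
&\le e^{y'-y+\eps/2}\,u_{n-t'}(x-y')\\
&\le e^{-a+\eps}\,u_{n-t+j}(x-y+a+\eps)\le\Lambda\bar u_{n-t}(x-y).
\end{align*}
Thus $J$ is disjoint from $B_t$. On $J$ we have
$\kappa_t\sqrt{r_t}\ge e^{-\eps/8}/2$, and so, by Claim \ref{cl:two},
\[
\int_{B_t}\kappa_t\sqrt{r_t}\,d\nu_t\le1-\int_J\kappa_t\sqrt{r_t}\,d\nu_t
\le1-\frac{pe^{-\eps/8}}4 .
\]
Claim \ref{cl:one} again gives \eqref{eq:contract}.

As $x$ was arbitrary, $D_n\le(1-c)D_{n-\ell}$ for all $n\ge|j|+\ell$. This
completes the proof of the Ratio theorem.\qed

\subsection*{Deduction of tightness}

We first remove the dependence of the error term on $x$.

\begin{corollary}\label{cor:ratio}
In the setting of the Ratio theorem, as $n\to\infty$ and uniformly in $x$,
\[
u_n(x)\le e^\eps\max\{1,e^{-a}\}\,u_{n+j}(x+a+\eps)+o(1).
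\]
\end{corollary}

\begin{proof}
For $x\le cn/2$, this is the Ratio theorem. For $x>cn/2$, we have
$u_{n+j}(x+a+\eps)\ge s-o(1)$ by \eqref{eq:speed} and \eqref{eq:norm}, while
$u_n(x)\le\Pr\{Z_n>0\}=s+o(1)$.
\end{proof}

We can now prove the Tightness theorem. In Case I we may assume that the walk is
normalized. Corollary \ref{cor:ratio}, with $j=-t$, any nonnegative
$a\in\Lat_{-t}$ and a small $\eps$, gives \eqref{eq:noburst}. In Case II we have
$M_{n+t}\ge M_n+tb$, so $u_{n+t}(x)\le u_n(x-tb)$, and \eqref{eq:noburst} holds
again. In both cases Lemma \ref{lem:DH} gives tightness. In Case III, tightness
of $(M_n-a_n)$ would imply $a_n/n\to-\infty$ by Lemma \ref{lem:super}. This
contradicts the necessary condition found in the Introduction.\qed

\section{Limit theorem in the regular case}\label{sec:limit}

The Ratio theorem shows that every subsequential limit of $u_n$, seen from $m_n$,
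is constant in time. Such a limit is then a traveling wave.

\begin{proof}[Proof of the Limit theorem]
We may assume that the walk is normalized. Take any sequence of integers $n$
tending to infinity. By Helly's theorem and a diagonal argument, it has a
subsequence along which the limits
\[
w_j(x)=\lim u_{n+j}(m_n+x)
\]
exist for all $j\in\Z$ and $x\in\R$.

Let $x\in\Lat_j$ and $x'\in\Lat_{j'}$. Apply Corollary \ref{cor:ratio} with time
shift $j'-j$. In the nonlattice case take $a=x'-x-\eps$. In the lattice case take
$a=x'-x$, and note that $u_{n+j'}(m_n+x'+\eps)=u_{n+j'}(m_n+x')$ for $\eps<h$.
Passing to the limit and letting $\eps\to0$, we obtain in both cases
\[
w_j(x)\le\max\{1,e^{x-x'}\}\,w_{j'}(x').
\]
Taking $x=x'$ shows that there is a single function $w$ on $\bigcup_j\Lat_j$
which agrees with each $w_j$ on $\Lat_j$. Moreover,
\[
w(x)\le w(x')\le e^{x'-x}w(x)\qquad\text{for }x\le x'.
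\]
So $w$ extends to a continuous nondecreasing function on $\mathbb H$.

Since $N$ is finite, bounded convergence in the identity $u_{n+j}=Tu_{n+j-1}$
gives $w_j=Tw_{j-1}$. If $x\in\Lat_j$, then $x-V_i\in\Lat_{j-1}$. Therefore
$w=Tw$ on $\bigcup_j\Lat_j$, and by continuity on $\mathbb H$. By the tightness
of $(M_n-m_n)$, we have $w(-\infty)=0$ and $w(\infty)=s$. Also
$w(x)\ge e^xw(0)\ge e^xs/2$ for $x\le0$, so $w$ takes values in $(0,1)$. Theorem
\ref{thm:ABM} now gives
\[
w(x)=g(x+\tau)\qquad\text{for all }x\in\mathbb H,
\]
where only $\tau$ may depend on the subsequence. It follows that
$\Pr\{Y>0\}=g(\infty)=s$, and that $g$ is an increasing homeomorphism from $\R$
onto $(0,s)$.

Along the subsequence, $u_n(m_n)\to g(\tau)$. The initial sequence was arbitrary,
so $u_n(m_n)$ lies in a compact subset of $(0,s)$ for all large $n$. Define $a_n$
by
\[
g(m_n-a_n)=u_n(m_n).
\]
Then $m_n-a_n$ is bounded, and it tends to $\tau$ along the subsequence. Along
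the subsequence we therefore have
\[
u_n(m_n+x)-g(m_n+x-a_n)\longrightarrow0\qquad\text{for every }x\in\Lat_0 .
\]
The convergence is uniform on $\Lat_0$, because the functions are monotone, $g$
is continuous and $\sup_xu_n(x)\to s$. Since $m_n+\Lat_0=\Lat_n$ and the initial
sequence was arbitrary, \eqref{eq:limit} follows.

Finally, fix $x\in\Lat_1$. Along the subsequence, $u_{n+1}(m_n+x)\to g(x+\tau)$.
By \eqref{eq:limit}, the same quantity equals $g(m_n+x-a_{n+1})+o(1)$. Hence
$m_n-a_{n+1}\to\tau$, and so $a_{n+1}-a_n\to0$ along the subsequence. As before,
this then holds along the full sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
If $\phi\equiv\infty$ on $(0,\infty)$, then $b=-\infty$ because
$\E\{N\}<\infty$. We are then in Case III, where tightness fails. Otherwise the
walk is regular, and the nonlattice case is the Limit theorem.

Suppose that the walk is lattice and normalized, and that some centering of $M_n$
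converges in law. Let $\omega$ be a limit point of $nb_0-a_n$ modulo $h$. By
\eqref{eq:limit}, the set of values of the limiting distribution function is
$\{g(x)/s:x\in\omega+h\Z\}$. This set determines $\omega$, since $g$ is
injective. So $nb_0-a_n$ converges modulo $h$. As $a_{n+1}-a_n\to0$, this forces
$b_0\in h\Z$, and then forces $a_n$ to converge in $\R$. But
$a_n=m_n+O(1)\to\infty$ by \eqref{eq:first}.
\end{proof}

\subsection*{Partition functions}

The same proof gives the freezing phenomenon predicted by Derrida and Spohn
\cite{DS}, which Madaule \cite{Mad} proved under the conditions of \cite{Ai}.

\begin{proposition}
Let the walk be nonlattice and satisfy the assumptions of the Limit theorem. For
every $\beta\ge\theta_*$ there are constants $c_n>0$ such that, for all $t>0$,
\[
\E\Bigl\{\exp\Bigl(-t\,c_n\sum_{|v|=n}e^{-\beta X(v)}\Bigr)\Bigr\}
\longrightarrow\E\bigl\{\exp\bigl(-Yt^{\theta_*/\beta}\bigr)\bigr\}.
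\]
\end{proposition}

\begin{proof}
Normalize the walk, so that $\beta\ge1$. In the nonlattice case, the proofs of
Lemma \ref{lem:DH}, the Ratio theorem, Corollary \ref{cor:ratio} and the Limit
theorem use only the following properties of $(u_n)$. Each $u_n$ is nondecreasing
and right-continuous, $u_{n+1}=Tu_n$, $u_n(x)\le e^x$,
$u_n(\infty)=\Pr\{Z_n>0\}$, and $u_n(\delta n)\to s$ for every $\delta>0$. All of
them hold if we start instead from $u_0(x)=1-\exp(-e^{\beta x})$, which gives
\[
u_n(x)=1-\E\Bigl\{\exp\Bigl(-e^{\beta x}\sum_{|v|=n}e^{-\beta X(v)}\Bigr)\Bigr\}.
\]
So $u_n(a_n+x)\to g(x)$ for a suitable sequence $(a_n)$. Take
$c_n=e^{\beta a_n}$ and $t=e^{\beta x}$.
\end{proof}

\section{The delay for heavy-tailed offspring}\label{sec:delay}

In this section we prove the Delay theorem. We normalize the walk and write
$\rho=\E\{Z\}$, which is finite because the model is regular. The function $\phi$
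is finite near $1$ and minimal there. So $S_1$ has mean zero, and has exponential
moments on both sides. Since $a_n=m_n+O(1)$, we must show that $m_n$ is of order
\[
A_n:=\log n+\Psi(n).
\]
The function $q$ is nonincreasing and tends to zero. Hence $A_n$ is nondecreasing
and $A_n=o(n)$.

\subsection*{A Feynman--Kac formula}

Let $K(p)=1-\E\{(1-p)^Z\}$ and $\tilde u_k(x)=\E\{u_k(x-W)\}$, so that
$u_{k+1}=K(\tilde u_k)$. Since $K$ is concave, the function
$R(p)=\log(\rho p/K(p))$, with $R(0)=0$, is nonnegative, nondecreasing and
bounded on $[0,1]$. We have
\[
u_{k+1}(x)=e^{-R(\tilde u_k(x))}\,\E\{e^{S_1}u_k(x-S_1)\},
\]
and iterating gives
\begin{equation}\label{eq:FK}
u_n(x)=\E\Bigl\{e^{S_n}\one\{S_n\le x\}
\exp\Bigl(-\sum_{i<n}R\bigl(\tilde u_{n-1-i}(x-S_i)\bigr)\Bigr)\Bigr\}.
\end{equation}
We call the sum in the exponent the \emph{killing}. Note that
\begin{equation}\label{eq:tilde}
u_{k+1}(x)/\rho\le\tilde u_k(x)\le\min\{1,e^x\}.
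\end{equation}
The quantity $\rho p-K(p)$ is the expectation of $Zp-1+(1-p)^Z$. This variable
lies between $0$ and $\min\{Zp,Z^2p^2\}$, and it is at least $Zp/2$ when
$Zp\ge2$. Since $R$ is bounded, $R(p)$ is comparable to $1-K(p)/(\rho p)$. It
follows that
\begin{equation}\label{eq:R}
c\,q(y+1)\le R(e^{-y})\le C\bigl(q(y/2)+e^{-y/2}\bigr)\qquad\text{for }y\ge0 .
\end{equation}

\subsection*{The upper bound}

We send the random walk away from the region where the killing is strong, one
dyadic scale at a time, and then bring it back.

\begin{lemma}\label{lem:block}
There are constants $C_0$ and $C$ with the following property. Let $L\ge C_0$,
let $t$ be an integer with $C_0L\le t\le10L^2$, and let $J$ be $[L/2,L]$ or
$[2L,4L]$. Started anywhere in $[L,2L]$, the random walk stays above $L/2$ for
$t$ steps and ends in $J$ with probability at least $\exp(-C(1+L^2/t))$.
\end{lemma}

\begin{proof}
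Let $k=\lceil L^2/t\rceil$ and $\ell=L/k$. Then $\ell\ge C_0/11$ and
$\ell^2\le t/k\le11\ell^2$. Divide the $t$ steps into $k$ nearly equal periods.
Consider the linear path from the starting point to the midpoint of $J$. It stays
at or above $3L/4$, and it moves by at most $5\ell/2$ in each period if $C_0$ is
large.

Suppose that the walk is within $\ell/8$ of this path at the start of a period.
By Donsker's theorem, with probability at least a constant $p>0$, it stays within
$\ell/4$ of the path during the period and ends within $\ell/8$ of it. The
required event therefore has probability at least $p^k$.
\end{proof}

Define
\[
t_i=\Bigl\lceil\min\Bigl\{4^i,\ 2^i/\sqrt{q(2^{i-2})}\Bigr\}\Bigr\rceil,\qquad
c_i=4^i/t_i\ge1 .
\]
Before rounding, $t_i$ at least doubles at each step, and $t_i/2^i\to\infty$. Fix
a large $i_0$ such that $2^{i_0}\ge C_0$ and $t_i\ge C_02^i$ for $i\ge i_0$. For
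large $n$, let $I$ be the first index with $t_I>n/10$. Then
$\sum_{i_0\le i<I}t_i\le n/5+O(\log n)$. We ask the random walk, started at $0$,
to do the following.
\begin{enumerate}
\item[(i)] Reach $[2^{i_0},2^{i_0+1}]$ in $4^{i_0}$ steps.
\item[(ii)] For $i=i_0,\dots,I-1$, move up as in Lemma \ref{lem:block}, with
$L=2^i$ and $t=t_i$.
\item[(iii)] Move down as in Lemma \ref{lem:block} with $L=2^I$. The duration $t$
is chosen so that the five stages take $n$ steps in total; thus $t\in[n/2,n]$.
\item[(iv)] For $i=I-1,\dots,i_0$, move down as in Lemma \ref{lem:block}, with
$L=2^i$ and $t=t_i$.
\item[(v)] Reach $[-2^{i_0},0]$ in $4^{i_0}$ steps.
\end{enumerate}

We use \eqref{eq:FK} with $x=0$. Stages (i) and (v) have probability bounded
below, by the central limit theorem, and contribute a bounded amount of killing.
During a move with $L=2^i$, \eqref{eq:tilde} and \eqref{eq:R} bound the killing
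per step by
\[
C\bigl(q(2^{i-2})+4^{-i}\bigr)\le C4^i/t_i^2 .
\]
So each move in (ii) and (iv) has probability at least $e^{-Cc_i}$ and killing at
most $Cc_i$. In stage (iii) we have $5t_{I-1}\le t<10t_I$, so the lemma applies.
There both $4^I/t$ and $t\,4^I/t_I^2$ are at most $C4^I/n\le Cc_{I-1}$.
Altogether,
\[
u_n(0)\ge\exp\Bigl(-C\sum_{i_0\le i<I}c_i\Bigr).
\]

Fix $y\ge0$. If $2^{i-2}\le y$, then
\[
c_i\le1+2^i\sqrt{q(2^{i-2})}\le1+8\int_{2^{i-3}}^{2^{i-2}}\sqrt{q(z)}\,dz .
\]
If $2^{i-2}>y$, then either $c_i=1$ or $t_i\ge2^i/\sqrt{q(2^{i-2})}$, and in the
second case $c_i\le t_i\,q(y)$. Therefore
$\sum_{i_0\le i<I}c_i\le I+8\int_0^y\sqrt q+nq(y)$. Taking the infimum over $y$,
we conclude that
\begin{equation}\label{eq:low}
u_n(0)\ge e^{-CA_n}.
\end{equation}

Now keep only the children $i\le L$ with $V_i\le L$, where $L$ is so large that
the mean number $\rho'$ of such children exceeds $1$. By the second moment
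method, for every $t$ there are at least $(\rho')^t/2$ particles of generation
$t$ in $(-\infty,Lt]$ with probability at least $c$. Choose $t=O(A_n)$ with
$(\rho')^tu_n(0)\ge1$, which is possible by \eqref{eq:low}. Then
$u_{n+t}(Lt)\ge c$, so $m_{n+t}\le Lt+C$ by tightness. The increments of $(m_n)$
are bounded, by the Limit theorem. Hence
\begin{equation}\label{eq:upper}
m_n\le CA_n .
\end{equation}

\subsection*{The lower bound}

Let $n$ be large, and put $B=1+\max_{k\le n}m_k$. By \eqref{eq:upper},
$B\le CA_n=o(n)$. Since $S_1$ is centered and nondegenerate, there are
$\delta,p>0$ such that a particle has a child with displacement at most $-\delta$
with probability at least $p$. Thus $u_k(x)\ge p^l\,u_{k-l}(x+l\delta)$ for
$l\le k$. Taking $l=\lceil(z+B)/\delta\rceil$, we get
\[
u_k(-z)\ge e^{-C(z+B)}\qquad\text{for }n/2\le k\le n\text{ and }0\le z\le\delta n/4 .
\]
We use \eqref{eq:FK} with $x=m_n$, which is nonnegative by \eqref{eq:first}.
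Outside an event of probability at most $e^{-cn}$, we have $S_i\le\delta n/4$ for
all $i\le n$. In that case \eqref{eq:tilde} and \eqref{eq:R} show that the
killing at each step $i\le n/2$ is at least $U(S_i)$, where
\[
U(z)=c_*\,q\bigl(C_*(z^++B)\bigr)
\]
for suitable constants $c_*$ and $C_*$. Therefore
\begin{equation}\label{eq:sigma}
\frac s2\,e^{-m_n}\le\E\{e^{-\Sigma}\}+e^{-cn},\qquad\text{where }
\Sigma=\sum_{0\le i\le n/2}U(S_i).
\end{equation}

Let $F(z)=\beta\int_0^z\sqrt{U}$. This function is concave, because $U$ is
nonincreasing. Also $U\le c_*\rho$, and $\E\{e^{\lambda S_1}\}\le e^{C\lambda^2}$
for small $\lambda$. So if $\beta$ is a small enough constant, then
\[
\E\{e^{F(z+S_1)-F(z)}\}\le\E\{e^{\beta\sqrt{U(z)}\,S_1}\}\le e^{U(z)}
\qquad\text{for all }z .
\]
Hence $\exp(F(S_k)-\sum_{i<k}U(S_i))$ is a supermartingale. Put
\[
S^*=\max_{0\le i\le n/2}S_i,\qquad
\Psi'=\inf_{y\ge0}\Bigl\{F(y)+\frac n2\,U(y)\Bigr\}.
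\]
By the maximal inequality, $\Sigma\ge F(S^*)-\Psi'/2$ with probability at least
$1-e^{-\Psi'/2}$. We always have $\Sigma\ge\frac n2U(S^*)$. Adding the two bounds
gives $\Sigma\ge\Psi'/4$, and so $\E\{e^{-\Sigma}\}\le2e^{-\Psi'/4}$. A change of
variables shows that
\[
\Psi'\ge c\Bigl(\Psi(n)-\int_0^{C_*B}\sqrt{q(z)}\,dz\Bigr)=c\,\Psi(n)-o(A_n),
\]
since $q$ tends to zero and $B\le CA_n$. By \eqref{eq:sigma}, and because
$\Psi(n)=o(n)$, we get $m_n\ge c\,\Psi(n)-o(A_n)$. Averaging this with the bound
$m_n\ge\frac12\log n-C$ from \eqref{eq:first} gives $m_n\ge cA_n$. The Delay
theorem is proved.\qed

\subsection*{Examples}

Let $W$ be as in the Delay theorem.
\begin{enumerate}
\item[(i)] If $q(y)=O(y^{-2})$, the choice $y=\sqrt n$ gives
$\Psi(n)=O(\log n)$, and the delay is of order $\log n$. This includes the case
$\E\{Z\log^2Z\}<\infty$.
\item[(ii)] If $\Pr\{Z>k\}$ is of order $k^{-1}(\log k)^{-1-\alpha}$ with
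$0<\alpha<2$, then $q(y)$ is of order $y^{-\alpha}$. The best $y$ is of order
$n^{2/(2+\alpha)}$, and the delay is of order $n^{(2-\alpha)/(2+\alpha)}$.
\item[(iii)] Considering $y\le n$ and $y>n$ separately shows that
$\Psi(n)\ge c\,n\,q(n)$. Among distributions with a given finite mean, $q$ can
tend to zero arbitrarily slowly. So the delay can eventually exceed any
prescribed sequence which is $o(n)$. The Limit theorem still holds, although the
error term in \eqref{eq:speed} cannot be improved.
\end{enumerate}

\section{Conclusion}

For branching random walks with finite families, the centered minimum is tight
exactly when the speed is finite. For regular walks with a finite mean number of
children it also has a limit law, apart from the oscillations forced by a
lattice.

Some questions remain open. Suppose that a regular walk has $\phi(\theta)=\infty$
for all $\theta<\theta_*$, which requires $\E\{N\}=\infty$. Our proof still shows
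that every subsequential limit is a traveling wave. We do not know whether the
wave is always unique up to translation, and this is all that is missing for a
limit law. We have not treated infinite families, where particles far to the
right could contribute an extra term to the limiting equation.

It would also be interesting to know when the whole point process seen from the
minimum converges, and to find the constant in the Delay theorem. When $\Psi(n)$
is much larger than $\log n$ and $q$ is regularly varying, we expect the constant
to be given by a variational problem over the paths used in Section
\ref{sec:delay}.

\end{document}
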